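\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The $u$-invariant of Laurent series fields in any number of variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Yong Hu expressed the $u$-invariant of $k(\!(x,y)\!)$ in terms of function fields over $k$. We extend his formula to $n$ variables: $u(k(\!(t_1,\dotsc,t_n)\!))$ is twice the supremum of the $u$-invariants of ruled function fields of transcendence degree $n-1$ over $k$. This holds for every $n\ge2$ and every field $k$ of characteristic $0$, unless both numbers are at most $6\cdot2^n$. In particular it holds whenever some finite extension of $k$ has $u$-invariant larger than $4$. A similar formula is proved for function fields over $k(\!(t_1,\dotsc,t_n)\!)$.
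\end{abstract}

\section{Introduction}

Let $k$ be a field of characteristic $0$ and put $F_n=k(\!(t_1,\dotsc,t_n)\!)$. We use the $u$-invariant of Elman and Lam, so $u(K)$ is the least upper bound for the dimension of an anisotropic torsion quadratic form over $K$. Hu \cite[Thm.~1.1]{Hu} proved that
\[
u(F_2)=2\sup\{u(\ell(x))\mid \ell/k\text{ a finite extension}\}.
\]
For general $n\ge 2$ he obtained the inequalities
\begin{equation}\label{eqHu}
u(F_{n-1}(x))\ge u(F_n)\ge2\sup\{u(\ell(x_1,\dotsc,x_{n-1}))\mid\ell/k\text{ a finite extension}\}
\end{equation}
and conjectured that both are equalities \cite[Conj.~5.5]{Hu}.

Our first main result extends his formula to all $n$.

\begin{thm}\label{thmA}
Let $n\ge2$ and
\[
U=2\sup\{u(E(x))\mid E/k\text{ finitely generated of transcendence degree }n-2\}.
\]
Then $U\le u(F_n)\le u(F_{n-1}(x))\le\max\{U,\,6\cdot2^n\}$. In particular, if some finite extension of $k$ has $u$-invariant larger than $4$, then
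\[
u(k(\!(t_1,\dotsc,t_n)\!))=u(k(\!(t_1,\dotsc,t_{n-1})\!)(x))=U .
\]
\end{thm}

The field $k$ may be real or nonreal. The last hypothesis holds for instance if $\mathrm{cd}_2(k(\sqrt{-1}))\ge3$. Under it, the theorem proves the first equality conjectured by Hu, and it reduces the second to a question about finitely generated fields (see the end of Section~\ref{secLaurent}).

Write $u_m(k)$ for the supremum of $u(E)$ over the finitely generated extensions $E/k$ of transcendence degree $m$. Our second result is proved together with the first.

\begin{thm}\label{thmB}
For $d\ge1$ and $m\ge0$,
\[
2u_{m+d-1}(k)\le u_m(F_d)\le\max\{2u_{m+d-1}(k),\,6\cdot2^{m+d}\}.
\]
In particular, if $u_0(k)>4$, then $u_m(F_d)=2u_{m+d-1}(k)$ for all $m$ and $d$.
\end{thm}

The equality $u_1(k(\!(t)\!))=2u_1(k)$ is known for all $k$, by field patching \cite{HHK,CPS,BGvG}. See \cite{BDM} for other henselian fields and \cite{HHK2} for finite extensions of $F_2$. Leep \cite{Leep} treated function fields in several variables over complete discretely valued fields, using bounds for systems of quadratic forms. For Pythagoras numbers, Benoist \cite{Ben} proved bounds in all dimensions by cohomological methods.

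The proof has two parts. On a regular model, a form of dimension greater than $U$ has isotropic residue forms at the generic points of the strata of its degeneracy divisor, and residue forms of large Witt index at the other points. In Section~\ref{secLaurent} we build one approximate zero along all the strata, and then contract the strata of the closed fibre to a single point. Sections~\ref{secOdd}--\ref{secWitt} show that large Witt indices away from that point give an exact zero.

This second part adapts Heath-Brown's method for systems of $p$-adic forms \cite{HB}: minimize a model, and bound the number of linear combinations of low rank through their tangent spaces. Over the reals, indices of linear combinations are used in a similar way by Agrachev \cite{Ag}. We replace point counting by an analogue of the virtual Poincar\'e polynomial of \cite{MP}, built from numerical Chow groups modulo $2$ (compare \cite{Vi}). Our colength estimate combines leading terms, as in the theory of Okounkov bodies \cite{LM}, with a Frobenius comparison of the kind used in \cite{HMQS}.

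We use Hironaka's resolution of singularities freely. We also use Springer's theorems on odd degree extensions and on complete discretely valued fields \cite{Lam}, and the inequality
\begin{equation}\label{eqRes}
u(K)\ge2u(\kappa)
\end{equation}
for a discrete valuation of $K$ with residue field $\kappa$. It is an equality if $K$ is complete \cite[Prop.~2.1]{Hu}.

\section{Points of odd degree using Witt indices}\label{secOdd}

\begin{lemma}\label{lemMu}
There is a group homomorphism $\mu:K_0(\mathrm{Var}_k)\to\mathbb Z[T]$ such that $\mu(\operatorname{Spec}k)=1$, $\mu(Z\times\mathbb A^1)=T\mu(Z)$ and $\deg\mu(Z)\le\dim Z$. Moreover $\mu(Z)=0$ if $Z$ has no closed point of odd degree.
\end{lemma}
\begin{proof}
For $Z$ smooth and projective, let the coefficient of $T^i$ in $\mu(Z)$ be the rank of the degree pairing $\mathrm{CH}_i(Z)/2\times\mathrm{CH}^i(Z)/2\to\mathbb F_2$. This rank is finite, since the pairing factors through geometric \'etale cohomology. It is an additive function of the Chow motive of $Z$, so $\mu$ satisfies the blowup relations. By Bittner's theorem \cite{Bi} these relations present $K_0(\mathrm{Var}_k)$. The first three properties follow from the projective bundle formula and resolution.

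Suppose that $Z$ has no point of odd degree. By the moving lemma for zero-cycles, neither does a smooth compactification of a smooth open subset of $Z$. By induction on the dimension, $[Z]$ is a combination of smooth projective varieties without points of odd degree. For these all the pairings vanish.
\end{proof}

The Witt index of a degenerate form means that of its nondegenerate part.

\begin{prop}\label{propOdd}
Let $\Psi:V\to W$ be a polynomial map of degree at most $2$ between finite-dimensional $k$-vector spaces. View each scheme point $\alpha\ne0$ of the affine space $W^*$ as a linear form on $W\otimes k(\alpha)$. Suppose that whenever $\alpha\circ\Psi$ has a critical point in $V\otimes k(\alpha)$, the Witt index of its quadratic part exceeds $\operatorname{trdeg}_kk(\alpha)$. Then $\Psi$ has a zero in an extension of $k$ of odd degree.
\end{prop}
\begin{proof}
Let $Z=\Psi^{-1}(0)$ and $I_c=\{(\alpha,v)\mid\alpha(\Psi(v))=c\}$ for $c=0,1$. Projecting to $V$ gives $\mu(I_0)-\mu(I_1)=T^{\dim W}\mu(Z)$.

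Now project to $W^*$. The origin contributes $T^{\dim V}$. Let $\alpha\ne0$ be a point and $Y$ a small dense open subset of its closure. If $\alpha\circ\Psi$ has no critical point, then over $Y$ it has the form $v_1+g(v_2,v_3,\dotsc)$, and $Y$ contributes $0$. Otherwise it has the form $\sum_{i\le w}v_iv_i'+g(v'')$ in suitable affine coordinates, with $w>\dim Y$. The part where $(v_1,\dotsc,v_w)\ne0$ contributes $0$, and the rest has dimension at most $\dim Y+\dim V-w<\dim V$.

Finitely many such $Y$ partition $W^*\setminus\{0\}$. Hence $\mu(Z)\ne0$.
\end{proof}

\section{Colength estimates using monomials and Frobenius}

A \emph{system} over a ring consists of finitely generated modules $V_1,\dotsc,V_N,W$ and symmetric bilinear maps $b_i:V_i\times V_i\to W$. A \emph{pair} $(M,C)$ consists of submodules $M_i\subseteq V_i$ and $C\subseteq W$ with $b_i(M_i,M_i)\subseteq C$ for all $i$. A system over a field is \emph{stable with weights} $\omega_i\ge0$ if every pair over the algebraic closure satisfies
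\[
\dim W/C\le\sum_i\omega_i\dim V_i/M_i .
\]

Let $\Lambda$ be a finite set and $\nu_1,\dotsc,\nu_N\in\{0,1\}^\Lambda$. For $J\subseteq\Lambda$, two indices $i,i'$ lie in the same \emph{$J$-class} if $\nu_i|_J=\nu_{i'}|_J$. For a monomial ideal $I\subseteq k[s_l:l\in\Lambda]$, let $I^J$ be the ideal obtained by setting $s_l=1$ for $l\notin J$.

\begin{lemma}\label{lemMon}
Let $\omega_{J,i}\ge0$ be rational numbers such that
\begin{equation}\label{eqSuper}
\sum_{i\in\mathcal C}\omega_{J,i}\ge\sum_{i\in\mathcal C}\omega_{J',i}\qquad\text{for all $J'\subseteq J$ and every $J'$-class $\mathcal C$}.
\end{equation}
Let $0<\gamma<\sum_i\omega_{\emptyset,i}$. Then there are nonzero monomial ideals $I_1,\dotsc,I_N$ with the following properties for every $J$.

$(\mathrm i)$ The ideal $I_i^J$ depends only on the $J$-class of $i$.

$(\mathrm{ii})$ Let $k[s]$ be a polynomial ring in $c$ variables, among them the $s_l$ with $l\in J$. Put $V_i=I_i^Jk[s]$, $b_i(v,v')=s^{\nu_i|_J}vv'$ and $W=\sum s^{\nu_i|_J}V_i^2$. Then for every $m$ the system of $k$-vector spaces $(V_i/(s)^mV_i,\,W/(s)^mW)$ is stable with weights $2^c\omega_{J,i}/\gamma$.
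\end{lemma}
\begin{proof}
In (ii), the pairs of given dimensions form a projective variety. Rescalings of the variables act on it. So do the units $g$ of $\bar k[s]/(s)^m$, by $g$ on $V_i$ and by $g^2$ on $W$. By Borel's fixed point theorem it suffices to prove
\begin{equation}\label{eqBal}
\gamma2^{-c}\dim W/C\le\sum\omega_{J,i}\dim V_i/M_i
\end{equation}
for pairs of monomial ideals of finite codimension. Slice by the exponent of a variable outside $J$. The slice $a$ of $M$ forms a pair with each of the slices $2a$ and $2a+1$ of $C$. This reduces \eqref{eqBal} to the case $c=|J|$. If it holds in that case, we call $J$ \emph{$\gamma$-balanced}. Given (i), one may replace the $M_i$ of a $J$-class by the one of least codimension. So only the total weight of each class matters, and it is enough to test families $M$ that are constant on classes.

Start with $I_i=(1)$. The empty set is balanced with the constant $\sum\omega_{\emptyset,i}$. We treat the other $J$ by increasing size, lowering the constant slightly each time. Suppose that the earlier sets are $\gamma'$-balanced, and let $\gamma''\in(\gamma,\gamma')$ be rational. We claim that
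\begin{equation}\label{eqFunc}
\sum\omega_{J,i}\dim V_i/M_i-\gamma''2^{-|J|}\dim W/C
\end{equation}
is bounded below on monomial pairs.

Fix $l\in J$ and let $m$ exceed all exponents in the generators of the $V_i$. Slice by the exponent of $s_l$. For $a\ge m$, the slice $a$ of $M$ and either of the slices $2a+1$, $2a+2$ of $C$ form a pair for $J\setminus\{l\}$. By \eqref{eqSuper}, $\gamma'2^{-|J|}$ times the number of monomials of $W/C$ with exponent $>2m$ is at most the weighted number of monomials of the $V_i/M_i$ with exponent $\ge m$. Now add all monomials with exponent $>2m$ to $M$ and $C$, and go on to the next $l$. Only the exponents in $[m,2m]$ can be counted again. Choosing $m$ among $\lceil1/\eps\rceil$ fixed large powers of $3$, we can make them carry at most the fraction $\eps$ of the weight. Hence
\[
\gamma'2^{-|J|}\dim W/C\le(1+|J|\eps)\sum\omega_{J,i}\dim V_i/M_i+O_\eps(1),
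\]
which proves the claim.

The values of \eqref{eqFunc} are discrete. So it has a minimizer among the families $M$ that are constant on $J$-classes, with $C=\sum s^{\nu_i|_J}M_i^2$. Replace $I_i$ by its intersection with the ideal generated by $M_i$. Then $I_i^J=M_i$, and $J$ is $\gamma''$-balanced by minimality. The ideals $I_i^{J'}$ with $J\not\subseteq J'$ have not changed.
\end{proof}

From now on $R=k[\![t_1,\dotsc,t_d]\!]$ with $d\ge1$, $\fm$ is its maximal ideal, and $S=R[z_0,\dotsc,z_r]$ is graded by the degree in $z$. A \emph{graded pair} in a graded system over $S$ is a pair of graded submodules of the $V_i\otimes_kF$ and $W\otimes_kF$, for some field extension $F/k$, whose quotients are killed by a power of $\fm$. We omit $F$ from the notation and write $|B|_j=\dim_FB_j$.

\begin{lemma}\label{lemFrob}
Let $P_1,\dotsc,P_\rho\in S$ be forms of the same positive degree. Let $\Delta\ne0$ be their Jacobian determinant with respect to $\rho$ of the variables $t_1,\dotsc,t_d,z_1,\dotsc,z_r$. Put $e=d+r-\rho$, $f=z_0^{r+2}\Delta^3$ and $c=\deg f-r$. Let $(V_i^0,W^0)$ be a system over $k$ that is stable with weights $\omega_i$, and let $(V_i,W)$ be its tensor product with $S$. Then every graded pair with $(P)W\subseteq C$ satisfies
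\[
|W/(C:z_0f^3)|_{2j-r}\le2^e\sum\omega_i\,|V_i/M_i|_{j+c}\qquad(j\ge1).
\]
\end{lemma}
\begin{proof}
We may assume that $F$ is algebraically closed and that $(P)V_i\subseteq M_i$. Let $\fm^\tau$ kill the quotients. Truncating the $P_l$ modulo $\fm^{\tau+1}$, we replace $S$ by $F[t,z]$. All the data are then defined over a finitely generated ring. The pair conditions, stability and the dimensions in question persist at a general closed point of its spectrum. So we may assume that $F$ is algebraically closed of characteristic $p>0$. If $\Delta$ has become zero, the left side vanishes.

Let $B=F[t,z]/(P)$. Let $\tilde B$ be the product of the quotients of $B$ by its minimal primes not containing $z_0\Delta$. Let $y=(z_0,y_1,\dotsc,y_e)$ be the variables not used in forming $\Delta$. The ring $B[1/z_0\Delta]$ is \'etale over $F[y]$. So for large powers $q$ of $p$, the element $(z_0\Delta)^q$ kills the kernel and cokernel of $B\to\tilde B$. Let $B_q$ be the part of $\tilde B^{1/q}$ in integer degrees.

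\smallskip
\emph{Step 1. There are $B$-linear maps $\iota:B^{q^e}\to B_q$ and $\pi:B_q\to B^{q^e}$, of degrees $r$ and $c$, with $\iota\pi=f$ and $\pi\iota=f$.}

Let $T:F[t,z]^{1/q}\to F[t,z]$ be the coefficient of $(\prod t_l\prod z_l)^{(q-1)/q}$ in the monomial basis. This is the iterated Cartier operator on forms of top degree. Compute it in the $p$-basis $(y,P)$ of $F(t,z)$. One finds that $T((\Delta y^aP^b)^{1/q})$ equals $\Delta$ if all exponents are $q-1$, and equals $0$ if some exponent is not $-1$ modulo $q$. For $a\in\{0,\dotsc,q-1\}^{e+1}$ put
\[
T_a(g)=T\big(g\,(\Delta\, y^{q-1-a}P^{q-1})^{1/q}\big).
\]
This map sends $(P)^{1/q}$ into $(P)$, so it induces $T_a:B^{1/q}\to B$. Here $B^{1/q}$ is the Frobenius pushforward of $B$. We have $T_a(y^{a'/q})=\Delta\,\delta_{aa'}$. Multiplication by $(z_0\Delta)^2$ gives a well-defined map $\tilde B^{1/q}\to B^{1/q}$.

Exactly $q^e$ of the monomials $y^{a/q}$ have integer degree $d_a$, and $0\le d_a\le r$. Let $\iota$ send the basis vectors to the $z_0^{r-d_a}y^{a/q}$, and put $\pi(g)=(z_0^{d_a}T_a((z_0\Delta)^2g))_a$. Then $\pi\iota=f$. The map $\iota$ becomes bijective on inverting $z_0\Delta$, which is a nonzerodivisor on $B_q$. So $\iota\pi=f$ too.

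\smallskip
\emph{Step 2. Passing to $\tilde B^{1/q}$.}

View $(M,C)$ as a pair over $B$. Let $M_i'\subseteq V_i^0\otimes\tilde B^{1/q}$ be the submodule generated by $\pi^{-1}(M_i^{q^e})$, and let $C'=(C\tilde B^{1/q}:f^2)$. Since $\iota\pi=f$, this is a pair in the system $(V_i',W')=(V_i^0,W^0)\otimes\tilde B^{1/q}$. Using $\pi$, and then $z_0^{e/q}\iota$ with $q\ge e$, we get
\[
|V_i'/M_i'|_j\le q^e|V_i/M_i|_{j+c},\qquad q^e|W/(C:z_0f^3)|_{2j-r}\le|W'/C'|_{2j+e/q}.
\]
Identify $\tilde B^{1/q}$ with $\tilde B$ by taking $q$-th powers. This replaces $(V_i^0,W^0)$ by a conjugate system, which is still stable. With the new grading, it remains to prove that
\begin{equation}\label{eqFat}
|W'/C'|_{2qj+e}\le2^e\sum\omega_i|V_i'/M_i'|_{qj}+O(q^{e-1})\qquad(q\to\infty).
\end{equation}

\smallskip
\emph{Step 3. Leading terms.}

The modules split along the factors of $\tilde B$, so we may assume that $\tilde B$ is a domain. Let $L(a,j)\subseteq\tilde B_j$ be spanned by the monomials of degree at most $a$ in $t$. Put $L=L(qd\tau,qj)$ and $L'=L(2qd\tau+e,2qj+e)$. The bigraded Hilbert polynomial has total degree $e$, so $\dim L'=2^e\dim L+O(q^{e-1})$. As the $t_l^{q\tau}$ kill $W'/C'$, the space $W^0\otimes L'$ maps onto $(W'/C')_{2qj+e}$.

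Set $z_0=1$ and choose a closed point with $\Delta\ne0$. Expand functions in the local coordinates obtained by translating $y_1,\dotsc,y_e$, and take lexicographically lowest terms. The elements of $L$ have exactly $\dim L$ distinct leading exponents $a\in\mathbb N^e$. For such $a$, let $M_{i,a}\subseteq V_i^0$ be the space of leading coefficients of $M_i'\cap(V_i^0\otimes L)$ at $a$. Then $\sum_a\operatorname{codim}M_{i,a}\le|V_i'/M_i'|_{qj}$.

For each $\epsilon\in\{0,1\}^e$, the space $L(e,e)$ contains an element with leading exponent $\epsilon$. So the space of leading coefficients of $C'\cap(W^0\otimes L')$ at $2a+\epsilon$ contains every $b_i(M_{i,a},M_{i,a})$. By stability its codimension is at most $\sum_i\omega_i\operatorname{codim}M_{i,a}$. The exponents $2a+\epsilon$ are distinct, and they are all but $O(q^{e-1})$ of the leading exponents of $L'$. Summing gives \eqref{eqFat}.
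\end{proof}

\section{Isotropy using large Witt indices on a model}\label{secWitt}

Let $K$ be a finitely generated extension of $F_d$ of transcendence degree $n-d$. A \emph{model} is an integral projective $R$-scheme with function field $K$. It has dimension $n$.

Let $(D_l)_{l\in\Lambda}$ be regular divisors with normal crossings on a regular open subset of a model. Let $\phi=\langle g_1,\dotsc,g_N\rangle$ be a form with
\[
\operatorname{div}g_i=2E_i+\sum_l\nu_{il}D_l,\qquad\nu_i\in\{0,1\}^\Lambda .
\]
For a point $\zeta$ put $J(\zeta)=\{l\mid\zeta\in D_l\}$, and choose local equations $s_l$ of these divisors. After rescaling the basis, the entries of a $J(\zeta)$-class are units times one monomial $s^\nu$, with $\nu\in\{0,1\}^{J(\zeta)}$. The residues of these units define the \emph{residue form} $\phi_{\zeta,\nu}$ over $\kappa(\zeta)$. By Springer's theorem, its Witt class depends only on that of $\phi$, and does so additively.

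\begin{prop}\label{propKey}
Let $X$ be a model and $o$ a $k$-point of its closed fibre, with $X\setminus\{o\}$ regular. Let $(D_l)$ and $\phi$ be as above on $X\setminus\{o\}$. Let $\delta$ be a measure on $\{0,1\}^\Lambda$, with nonnegative rational values and total mass less than $N-2^{n+1}$. Write $\delta_J$ for its image on $\{0,1\}^J$. Suppose that
\begin{equation}\label{eqAn}
\dim(\phi_{\zeta,\nu})_{an}\le\delta_{J(\zeta)}(\nu)
\end{equation}
for all $\nu$ and all points $\zeta\ne o$ of the closed fibre.

Then there is an ideal $\mathfrak w\subseteq\cO_{X,o}$, vanishing only on $\{o\}\cup\bigcup D_l$, such that for all $\beta\in\fm_o$ and $\eta\in\mathfrak w$ the equation
\[
\phi(v)+\beta y^2+y+\eta=0
\]
has a solution over an extension of $K$ of odd degree.
\end{prop}

The rest of this section proves the proposition. If the $J$-class of $i$ has $N'$ elements, put
\[
\omega_{J,i}=\tfrac12\max\{0,\,1-\delta_J(\nu_i|_J)/N'\}.
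\]
These weights satisfy \eqref{eqSuper}, and $\sum\omega_{\emptyset,i}>2^n$. Apply Lemma~\ref{lemMon} with $\gamma=2^n\theta$ for some $\theta>1$.

Substitute the ideal sheaf of $D_l$ for $s_l$ in $I_i$ and multiply by $\cO(E_i)$. This gives fractional ideals $\cV_i$ on $X\setminus\{o\}$. Extend them coherently across $o$ in such a way that $\cW=\sum g_i\cV_i^2$ is contained in $\cO_X$. We will take $\mathfrak w=\cW_o$. Fix an embedding $X\subseteq\operatorname{Proj}S$. We obtain the graded system
\[
V_i=\bigoplus_{a\ge0}H^0(X,\cV_i(a)),\qquad W=\bigoplus_{a\ge0}H^0(X,\cW(a)),\qquad b_i(v,v')=g_ivv' .
\]
Put $V=\bigoplus V_i$. We identify points of $X$ with homogeneous primes $\fp$ of $S$. For $\fp\ne o$ we write $\omega_i(\fp)=\omega_{J(\fp),i}$.

\begin{lemma}\label{lemGen}
Let $\fp\ne o$ and $m\ge1$. There are a form $f\notin\fp$ and integers $c,j_0$ such that, for $j\ge j_0$, every graded pair with $\fp^mW\subseteq C$ satisfies
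\[
\theta\,|W/(C:f)|_{2j+c}\le\sum\omega_i(\fp)\,|V_i/M_i|_j .
\]
\end{lemma}
\begin{proof}
Assume $z_0\notin\fp$, and let $e$ be the dimension of the closure of $\fp$. Choose forms $P_1,\dotsc,P_\rho$ of the same degree whose dehomogenizations are regular parameters of $\operatorname{Proj}S$ at $\fp$. Thus $\rho=d+r-e$. Arrange that the first $n-e$ give regular parameters $s$ of $X$ which include equations of the $D_l$ through $\fp$, and that the others vanish on $X$. By the Jacobian criterion \cite[\S30]{Mat}, some minor $\Delta$ as in Lemma~\ref{lemFrob} is not in $\fp$.

Let $T$ be obtained from $S/\fp^m$ by inverting all forms outside $\fp$, and let $\bar S$ be the image of $S$ in $T$. Newton's method moves the $\rho$ variables used in $\Delta$, by homogeneous elements of $\fp T$, to a common zero of the $P_l$. Substitution, by Taylor's formula, gives a graded ring homomorphism $\sigma:S\to T$. It kills $\fp$ and is the identity modulo $\fp$. Taylor's formula has finitely many terms here, so some form $g\notin\fp$ satisfies
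\[
g\,\sigma(S)\subseteq\bar S,\qquad g\,\sigma(\fm^{\tau+m}S)\subseteq\fm^\tau\bar S,\qquad g^{a+m+1}\bar S\subseteq\sigma(S)+g^a(P)\bar S
\]
for all $\tau,a\ge0$. Iterating the last inclusion, a power of $g$ multiplies $\bar S$ into $\sigma(S)[P]$.

The kernel of $W/\fp^mW\to W\otimes T$ is killed by a form outside $\fp$. So we may replace $V_i$ and $W$ by their images in $V_i\otimes T$ and $W\otimes T$. Let $(V_i^0,W^0)$ be the finite-dimensional system of Lemma~\ref{lemMon}(ii) in the $n-e$ variables $s$. Then $V_i\otimes T$ and $W\otimes T$ are the homogeneous localizations of $V_i'=V_i^0\otimes_k\sigma(S)$ and $W'=W^0\otimes_k\sigma(S)$. Under this identification each $b_i$ is a unit times the monomial form. Replace $g$ by a multiple, so that it clears the denominators of the inverses of these units, and so that $gV_i'\subseteq V_i$ and $gW\subseteq W'$.

Given $(M,C)$, let $M_i'$ be the $\sigma(S)$-module generated by $\{v\in V_i'\mid gv\in M_i\}$. Let $C'$ be generated by the products of the $M_i'$ under the monomial forms. This is a graded pair, with $g^4C'\subseteq C$ and $|V_i'/M_i'|_{j-\deg g}\le|V_i/M_i|_j$. Apply Lemma~\ref{lemFrob} to its preimage over $S$, with the weights $2^{n-e}\omega_i(\fp)/\gamma$. For a fixed form $f'\notin\fp$ and a fixed integer $c'$ we get
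\[
\theta\,|W'/(C':\sigma(f'))|_{2j+c'}\le\sum\omega_i(\fp)|V_i/M_i|_j .
\]
Multiplication by $g$ maps $W$ to $W'/(C':\sigma(f'))$, with kernel contained in $(C:g^5\sigma(f'))$. Take for $f$ a lift of $g^5\sigma(f')\in\bar S$.
\end{proof}

Let $F/k$ be a field extension and $\alpha\ne0$ a linear form on $(W_{2j}/\fm^\tau W_{2j})\otimes F$. Define a graded pair as follows. In degree $a$, let $M_i$ consist of the $v$ with $\alpha(b_i(v,V_{i,2j-a}))=0$. Let $C$ be generated by $\fm^\tau W$ and the $b_i(M_i,M_i)$. Put
\[
A_i=V_i/M_i,\qquad A=\textstyle\bigoplus A_i,\qquad Q=W/C .
\]
The parts of $A_i$ of degrees $a$ and $2j-a$ are in perfect duality, and the elements of $S$ are self-adjoint. In degree $j$, the module $A$ carries the nondegenerate part of $\alpha\circ\phi$. Let $w(\alpha)$ be its Witt index. Note that $|Q|_{2j}\ge1$, because $\alpha$ kills $C_{2j}$.

\begin{lemma}\label{lemWitt}
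Fix $e_0\ge0$. For all large $j$ the following holds, for all $F$, $\tau$ and $\alpha$. If $\alpha(GW_{j-e_0})=0$ for some $G\in S_{j+e_0}\otimes F$ with $G(o)\ne0$, then $w(\alpha)>|Q|_{2j}$.
\end{lemma}
\begin{proof}
Suppose that there is a sequence of counterexamples with $j\to\infty$. Fix a nonprincipal ultrafilter. The \emph{size} of a sequence of numbers is its ultralimit after division by $|A|_j+|Q|_{2j}$. For a sequence $B$ of graded modules, let $\lambda_a(B)\in[0,\infty]$ be the size of $|B|_{j+a}$. For $Q$ and its subquotients we use the degree $2j+a$ instead.

If $B$ is a quotient of a fixed finitely generated module and is killed by a power of $\fm$, then $|B|_{a+1}\le(1+O(1/a))|B|_a$, uniformly. Indeed, filtering by cyclic modules and passing to initial ideals reduces this to monomial quotients of $F[z]$. For these, double counting gives $(a+1)|B|_{a+1}\le(a+r+1)|B|_a$. Thus $\lambda_a(B)$ is nonincreasing in $a$. We put $\lambda(B)=\lim_{a\to-\infty}\lambda_a(B)$. This is additive in exact sequences and invariant under fixed shifts of degree.

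Call $B$ \emph{level} if $\lambda_a(B)$ is finite and constant, and $\lambda_a$ is nonincreasing for every quotient of $B$. Finite sums of level modules are level, and so are kernels, images and cokernels of homogeneous maps between them. Duality gives $\lambda_a(A_i)=\lambda_{-a}(A_i)$, so the $A_i$ are level.

For $\fp\in X$ define
\[
\lambda^\fp(B)=\sup_m\ \inf_{f\notin\fp}\ \lambda(f(B/\fp^mB)),
\]
where $f$ runs over forms. For $B=A_i$, duality allows us to replace $A_i/\fp^mA_i$ by the submodule $A_i[\fp^m]$ killed by $\fp^m$. Put
\[
\Sigma=\sum_{\fp\ne o}\sum_i\omega_i(\fp)\,\lambda^\fp(A_i).
\]

\emph{Step 1. If $B$ is a quotient of $W$, then $\lambda(B)\le\sum_\fp\lambda^\fp(B)$.}

We prove $\lambda(B/\fa B)\le\sum_{\fp\supseteq\fa}\lambda^\fp(B)$ by noetherian induction on homogeneous ideals $\fa$ containing that of $X$. If $\fa$ has no zero in $X$, the left side is $0$. Otherwise take a minimal $\fp\supseteq\fa$ in $X$, and choose $m$ and $g\notin\fp$ with $g\fp^m\subseteq\fa$. For $f\notin\fp$ we have
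\[
\lambda(B/\fa B)\le\lambda(f(B/\fp^mB))+\lambda(B/(\fa,fg)B).
\]
Apply the induction hypothesis to the last term and take the infimum over $f$.

\smallskip
\emph{Step 2. $\lambda^o(A)=\lambda^o(Q)=0$.}

Let $\fp=o$ and fix $m$. For $a$ beyond a fixed bound, $(V/\fp^mV)_a$ is the space of sections of the corresponding sheaf supported at $o$. So multiplication by $G$ maps it onto $(V/\fp^mV)_{a+j+e_0}$. By hypothesis $GA=0$. Hence $A/\fp^mA$ vanishes in degree $j+e_0+a$. It is level, so $\lambda(A/\fp^mA)=0$.

In large degrees $a$, the number $|Q/\fp^mQ|_{2a}$ is bounded. It is zero if $|A/\fp^mA|_a=0$, because $\cW=\sum g_i\cV_i^2$. So it is at most a constant times $|A/\fp^mA|_a$, and $\lambda(Q/\fp^mQ)=0$.

\smallskip
\emph{Step 3. $\theta\lambda(Q)\le\Sigma$.}

For $\fp\ne o$ and $g\notin\fp$, apply Lemma~\ref{lemGen} to the pair $((M+\fp^mV):g,\ (C+\fp^mW):g^2)$. This gives
\[
\theta\lambda(fg^2(Q/\fp^mQ))\le\sum\omega_i(\fp)\lambda(g(A_i/\fp^mA_i)).
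\]
Hence $\theta\lambda^\fp(Q)\le\sum\omega_i(\fp)\lambda^\fp(A_i)$. Now use Steps 1 and 2.

\smallskip
\emph{Step 4. The size of $w(\alpha)$ is at least $\Sigma$.}

Fix $\fp\ne o$, $m$ and $\eps>0$. Put $a_i=\inf_{f\notin\fp}\lambda(fA_i[\fp^m])$. Let $g\notin\fp$ be any form such that $B=gA[\fp^m]$ satisfies $\lambda(B)\le\sum a_i+\eps$. Then the kernel on $B$ of any form outside $\fp$ has $\lambda\le\eps$. We claim that $B_j$ contains a totally isotropic subspace $H$ whose dimension has size at least $\sum\omega_i(\fp)a_i-\eps$.

Suppose first that there is a $t\in\fm\setminus\fp$. It is nilpotent and self-adjoint on $B_j$, so $H=\sum_lt^l\ker(t^{2l}|B_j)$ is totally isotropic. A Jordan block of length $a$ contributes at least $\lfloor a/2\rfloor$ to $\dim H$. The number of blocks has size at most $\eps$, and $\omega_i(\fp)\le\frac12$. This proves the claim in this case.

Suppose now that $\fp$ is in the closed fibre. Consider one $J(\fp)$-class $\mathcal C$. Rescale the basis so that $g_i=u_is^\nu$ with units $u_i$. By Lemma~\ref{lemMon}(i), the stalks at $\fp$ of the $\cV_i$ with $i\in\mathcal C$ are then equal. By \eqref{eqAn}, the residue form has Witt index $w\ge\sum_{\mathcal C}\omega_i(\fp)$. Lift a totally isotropic family to vectors $e_1,\dotsc,e_w\in\cO_{X,\fp}^{\mathcal C}$ whose Gram matrix for $\langle u_i\rangle$ vanishes modulo $\fp^m$. Choose $i_0\in\mathcal C$ with $a_{i_0}$ maximal.

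On stalks, the $e_l$ define a map $\cV_{i_0}^{\oplus w}\to\bigoplus_{\mathcal C}\cV_i$ with a left inverse, and both maps have adjoints. Clear the denominators of these maps, of their adjoints and of the Gram relations. We get homogeneous maps
\[
A_{i_0}^{\oplus w}\to\textstyle\bigoplus_{\mathcal C}A_i\to A_{i_0}^{\oplus w}
\]
whose composite is a form outside $\fp$. The image of $(gA_{i_0}[\fp^m])^{\oplus w}$ under the first map lies in $B$, is totally isotropic, and has $\lambda\ge wa_{i_0}$. Different classes are orthogonal, so the claim follows.

Now take finitely many points $\fp_1,\fp_2,\dotsc$ other than $o$, ordered so that $\fp_l\not\subseteq\fp_{l'}$ for $l<l'$. At $\fp_{l'}$ choose $g$ in $\bigcap_{l<l'}\fp_l^m$. Then $g$ kills the earlier subspaces $H$. So the new one is orthogonal to them, and meets their sum in a space of size at most $\eps$. Letting $\eps\to0$ and $m\to\infty$ proves Step 4.

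\smallskip
\emph{Step 5. Conclusion.}

Since $w(\alpha)\le|Q|_{2j}$, Steps 3 and 4 give $\Sigma\le\lambda_0(Q)\le\Sigma/\theta$. As $\lambda_0(Q)\le1$ and $\theta>1$, we get $\Sigma=\lambda_0(Q)=0$. Hence $\lambda(A)=1$.

Let $B$ be the quotient of $W$ by the largest graded submodule whose part of degree $2j$ is killed by $\alpha$. We measure $B$ near degree $j$. Pairing with fixed generators of $V_i$ gives finitely many maps $A_i\to B$, which are jointly injective. For $\fp\ne o$, stability with $m=1$ and Nakayama's lemma show that $\cW_\fp$ is generated by the $g_i\cV_i^2$ with $\omega_i(\fp)>0$. So the images of these $A_i$ generate $B$ up to a fixed form outside $\fp$. They have $\lambda^\fp(A_i)=0$, because $\Sigma=0$. Hence $\lambda^\fp(B)=0$. In the same way $\lambda^o(B)=0$, by Step 2. By Step 1, $\lambda(B)=0$. Therefore $\lambda(A)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propKey}]
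Choose a form $h$ of degree $e_0>0$ with $h(o)\ne0$, such that $h\beta$ is a regular section and $h\eta\in W_{e_0}$. Take $j=le_0$ with $l$ large, and consider
\[
\Psi:V_j\oplus W_{j-e_0}\to W_{2j},\qquad\Psi(v,y)=\phi(v)+\beta h^2y^2+h^{l+1}y+\eta h^{2l}.
\]
Here $V_j$ is the part of $V$ of degree $j$. We check the hypothesis of Proposition~\ref{propOdd} for $\Psi$ modulo $\fm^\tau$.

Let $\alpha\ne0$ and $F=k(\alpha)$. If $\alpha\circ\Psi$ has a critical point $(v_0,y_0)$, then $\alpha$ kills $(h^{l+1}+2\beta h^2y_0)W_{j-e_0}$. The first factor does not vanish at $o$. So $w(\alpha)>|Q|_{2j}$ by Lemma~\ref{lemWitt}. Let $\partial$ be a $k$-derivation of $F$. Differentiate the relation $\alpha(b_i(v,v'))=0$ for $v,v'\in M_i$ of total degree $2j$. The terms with $\partial v$ and $\partial v'$ vanish, so $\partial\alpha$ kills $C_{2j}$. The map $\partial\mapsto\partial\alpha$ is injective. Hence $\operatorname{trdeg}_kF\le|Q|_{2j}<w(\alpha)$, as required.

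Let $k'$ be the fixed field of a pro-$2$ Sylow subgroup of $\operatorname{Gal}(\bar k/k)$. We have shown that $\Psi$ has a zero over $k'[\![t]\!]$ modulo every power of $\fm$. By the strong approximation theorem for complete local rings \cite{PP}, it has a zero over $k'[\![t]\!]$. The homomorphism $R\to k'[\![t]\!]$ is regular. By Popescu's theorem \cite{Po}, this zero comes from a smooth $R$-algebra mapping to $k'[\![t]\!]$. The closed fibre of that algebra has a point over a finite extension $k_1\subseteq k'$ of $k$, and this point lifts to $k_1[\![t]\!]$.

Dividing by $h^{2l}$ gives a solution of the required equation over $K\otimes_kk_1$. One factor of this algebra has odd degree over $K$.
\end{proof}

\section{Laurent series in $n$ variables}\label{secLaurent}

We keep the notation $K$, $R$, $n$ of the previous section. Let $X$ be a regular model and $D$ a simple normal crossings divisor on it. The generic points of the nonempty intersections of one or more components of $D$ will be called \emph{strata}.

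The dual complex $\Gamma$ has one simplex for each stratum $\xi$. A point of this simplex assigns weights to local equations $s$ of $D$ at $\xi$. It defines a valuation $v$ of $K$, which sends an element of $\hat\cO_{X,\xi}\cong\kappa(\xi)[\![s]\!]$ to the least weight of its monomials. For $g\in K^*$, the function $v\mapsto v(g)$ is continuous on $\Gamma$ (see \cite[\S\S3--4]{JM}). A set of exponents has finitely many minimal elements. Hence, for given $g_0,\dotsc,g_N\in K$ and general $c\in k^N$,
\begin{equation}\label{eqGeneral}
v\big(g_0+\textstyle\sum c_ig_i\big)=\min_{i\ge0}v(g_i)\qquad\text{for all }v\in\Gamma .
\end{equation}

\begin{lemma}\label{lemPlane}
Let $\phi=\langle f_1,\dotsc,f_N\rangle$ be anisotropic over $K$, with each $\operatorname{div}f_i$ supported on $D$. Suppose that at each stratum some residue form is isotropic of dimension at least $3$. Then $\phi$ has a subform $\langle c_0,-c_0a\rangle$ with $v(1-a)>0$ for all $v\in\Gamma$.
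\end{lemma}
\begin{proof}
Let $b$ be the bilinear form with $b(w,w)=\phi(w)$. For $w\ne0$ in $K^N$ put $v(w)=\frac12\min v(f_iw_i^2)$, so that $v(b(w,w'))\ge v(w)+v(w')$. Call $w$ \emph{good} at $v$ if $v(\phi(w))>2v(w)$. These notions do not change when the basis vectors are rescaled. Write $w^c=(c_iw_i)$ for $c\in k^N$.

It suffices to find a $w$ that is good on all of $\Gamma$. Indeed, \eqref{eqGeneral} gives $v(b(w,w^c))=2v(w)$ for general $c$. The plane spanned by $w$ and $w^c$ then has the required form, with $a=1-\phi(w)\phi(w^c)/b(w,w^c)^2$.

We add one simplex at a time. Let $w$ be good on a subcomplex $\Gamma'$. Let $\sigma\not\subseteq\Gamma'$ be a simplex with boundary in $\Gamma'$, and let $\xi$ be its stratum. The set $\sigma'\subseteq\sigma$ where $w$ is not good is compact and lies in the interior $\sigma^\circ$.

Let $\mathcal C$ be the class of an isotropic residue form of dimension $\ge3$ at $\xi$. Rescale so that its entries are units times one monomial, and so that the $w_i$ are regular at $\xi$. Expand $(w_i)_{i\in\mathcal C}$ as a power series in $s$ with vector coefficients. The residue form has infinitely many isotropic lines. Choose an isotropic vector that is not proportional to the coefficient of any minimal exponent of this series. Lift it to $e_0\in\cO_{X,\xi}^{\mathcal C}$, and extend by zero. Then $e_0$ is good on $\sigma^\circ$. Moreover
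\begin{equation}\label{eqIndep}
v(e_0-\lambda w)\le v(e_0)\qquad(\lambda\in K,\ v\in\sigma^\circ),
\end{equation}
since otherwise all coefficients of least weight would be proportional to the residue of $e_0$.

In the semilocal ring of $X$ at the strata, choose $g_1\ne0$ vanishing at $\xi$ but at no stratum of $\Gamma'$. Choose also $g_2\ne0$ vanishing on $D$. For large $l$, the value $v(g_1^l/g_2)$ is positive on $\sigma'$ and negative on $\Gamma'$. So a high power $g$ of $g_1^l/g_2$ satisfies $v(gw)>v(e_0)$ on $\sigma'$ and $v(gw)\le v(e_0)$ on $\Gamma'$. For general $c$ put
\[
e=e_0+gw^c,\qquad w'=\phi(w)e-2b(e,w)w .
\]
Then $\phi(w')=\phi(w)^2\phi(e)$. Let $v\in\Gamma'\cup\sigma$.

If $v(gw)\le v(e_0)$, then $v\notin\sigma'$, so $w$ is good at $v$. We have $v(e)\ge v(g)+v(w)$, and $v(b(e,w))=v(g)+2v(w)$ by \eqref{eqGeneral}. Hence $v(w')=v(g)+3v(w)$, and $w'$ is good at $v$.

If $v(gw)>v(e_0)$, then $v\in\sigma^\circ$ and $e$ is good at $v$. By \eqref{eqIndep}, $v(w')\le v(\phi(w))+v(e)$. Again $w'$ is good at $v$.
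\end{proof}

\begin{thm}\label{thmDiv}
Let $n\ge2$, and let $U\ge6\cdot2^n$ be an integer. Suppose that the function field of every prime divisor on every regular model of $K$ has $u$-invariant at most $U/2$. Then $u(K)\le U$.
\end{thm}
\begin{proof}
Suppose that $\phi=\langle f_1,\dotsc,f_N\rangle$ is an anisotropic torsion form with $N>U$. Choose a regular model $X$ whose reduced closed fibre $X_0$ is a divisor, with a simple normal crossings divisor $D$ containing $X_0$ and the supports of the $\operatorname{div}f_i$. The residue forms of $\phi$ are torsion. By \eqref{eqRes}, a point $\xi$ of codimension $c\ge1$ has
\begin{equation}\label{eqCodim}
u(\kappa(\xi))\le U/2^c .
\end{equation}
At a stratum of codimension $c$, some residue form has dimension greater than $U/2^c\ge6$, and is therefore isotropic. By Lemma~\ref{lemPlane},
\[
\phi\cong\langle c_0,-c_0a\rangle\perp\phi',\qquad\phi'=\langle g_1,\dotsc,g_{N-2}\rangle,
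\]
where $\epsilon=1-a\ne0$ has positive value on $\Gamma$.

\smallskip
\emph{Step 1. Making the new coefficients monomial at the strata.}

For $g\ne0$ regular at a stratum $\xi$, consider the ideal generated by the monomials in the expansion of $g$ at $\xi$. Finitely many monomial ideals can be made locally principal by blowing up closures of strata \cite{Go}. At a new stratum over $\xi$, the quotient of $g$ by the generating monomial is regular. It has value $0$ at the monomial valuations centred there, which belong to $\Gamma$ up to scaling. So it is a unit.

We may thus assume that there is an open set $\Omega\subseteq X$, containing all strata, on which $c_0$, $a$, $\epsilon$ and the $g_i$ have no zeros or poles outside $D$. The function $\epsilon$ vanishes along every component of $D$.

\smallskip
\emph{Step 2. Separating the strata from the remaining zeros and poles.}

Choose an ideal sheaf $\mathcal J$ with zero set $X\setminus\Omega$ such that $\epsilon\mathcal J\subseteq\cO(-D)$. Choose a regular model $X'\to X$, isomorphic over $\Omega$, on which $\mathcal J$ and $\mathcal J^2+\cO(-X_0)$ become invertible and the reduced preimage $D'$ of $D\cup(X\setminus\Omega)$ has simple normal crossings. Let $P\subseteq X'$ be the closure of $X_0\cap\Omega$. It is a union of components of $D'$.

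At a point of $P$, let $g$, $s_0$ and $s_D$ generate the pullbacks of $\mathcal J$, $\cO(-X_0)$ and $\cO(-D)$. One of $g^2$ and $s_0$ divides the other. But $s_0$ vanishes on $P$, and $g$ vanishes on no component of $P$. So $g^2\mid s_0\mid s_D$. Since $\epsilon\in(s_D/g)$, the function $\epsilon$ is regular near $P$ and vanishes on $D'$ there.

\smallskip
\emph{Step 3. Contracting $P$.}

Choose a line bundle $\mathcal L$ on $X'$ such that $\mathcal L$ and $\mathcal L(-P)$ are very ample. By Bertini's theorem, $\mathcal L$ has a section $z_0$ whose zero scheme is transversal to the closures of all strata of $D'$ contained in $P$. Let $z_1,\dotsc,z_r$ generate $H^0(\mathcal L(-P))\subseteq H^0(\mathcal L)$. Then $(z_0:\dotsb:z_r)$ is a morphism on the blowup $X''$ of $X'$ along $P\cap\{z_0=0\}$. Let $Y$ be its image.

The preimage of $o=(1:0:\dotsb:0)\in Y(k)$ is the strict transform of $P$. The rest of $X''$ maps isomorphically onto $Y\setminus\{o\}$. Locally over $X'$ it is given by an equation $z_0=xs_P$, where $s_P$ defines $P$ and $x$ is a new variable. By transversality $Y\setminus\{o\}$ is regular, and the components of $D'$ pull back to regular divisors $(D_l)_{l\in\Lambda}$ with normal crossings. No point of the closed fibre of $Y\setminus\{o\}$ lies over a stratum of $(X,D)$.

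\smallskip
\emph{Step 4. The residue forms of $\phi'$ on $Y$.}

Let $\Lambda_0$ be the set of components of $D$. Pullback of divisors gives a linear map $\mathbb F_2^{\Lambda_0}\to\mathbb F_2^\Lambda$. Take the image of the uniform measure of total mass $U/2$, and add a unit mass at the class of $\operatorname{div}c_0$ and one at the class of $\operatorname{div}(c_0a)$. Call the result $\delta$.

Let $\zeta\ne o$ be a point of the closed fibre of $Y$. Let its image $\xi\in X$ lie on exactly $c$ components of $D$. As $\xi$ is not a stratum, it has codimension at least $c+1$. By \eqref{eqCodim}, each of the $2^c$ residue forms of $\phi$ at $\xi$ has anisotropic part of dimension at most $U/2^{c+1}$. The form $\phi_{\zeta,\nu}$ is a sum of scalar multiples of those whose classes pull back to $\nu$. In the Witt group, $\phi'=\phi-\langle c_0,-c_0a\rangle$. Hence $\phi'$ and $\delta$ satisfy \eqref{eqAn}.

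The total mass of $\delta$ is $U/2+2$. This is less than $(N-2)-2^{n+1}$, because $N-U/2>3\cdot2^n\ge2^{n+1}+4$. So Proposition~\ref{propKey} applies to $\phi'$ on $Y$, and gives an ideal $\mathfrak w$.

\smallskip
\emph{Step 5. Conclusion.}

Let $\tilde\cO$ be the normalization of $\cO_{Y,o}$. It is finite over $\cO_{Y,o}$ and agrees with it away from $o$. Functions that are regular near $P$ belong to $\tilde\cO$. By Step 2, $\epsilon$ lies in the Jacobson radical of $\tilde\cO$ and vanishes on the $D_l$. So for large $m$,
\[
c_0^{\pm1}\epsilon^m\in\tilde\cO\qquad\text{and}\qquad\epsilon^m\tilde\cO\subseteq\mathfrak w\cap\fm_o .
\]
Replacing $a$ by $4a/(1+a)^2$ preserves its square class and replaces $1-a$ by $(1-a)^2/(1+a)^2$. Iterating, we find $a'\in aK^{*2}$ with $1-a'\in\epsilon^{4m}\tilde\cO$. Put $\beta=c_0\epsilon^{2m}\in\fm_o$ and $\eta=(1-a')/(4\beta)\in\mathfrak w$. The binary form $\beta y^2+yz+\eta z^2$ is isometric to $\langle\beta,-\beta a'\rangle\cong\langle c_0,-c_0a\rangle$.

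By Proposition~\ref{propKey}, $\phi$ is isotropic over an extension of odd degree. This contradicts Springer's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Put $n=m+d$. We prove the upper bound by induction on $n$. The case $n=1$ is the equality in \eqref{eqRes}. Let $n\ge2$ and assume that $u_{n-1}(k)$ is finite. Let $\kappa$ be the function field of a prime divisor on a regular model of $K$.

If the divisor lies in the closed fibre, then $\kappa$ has transcendence degree $n-1$ over $k$, so $u(\kappa)\le u_{n-1}(k)$. Otherwise its image in $\operatorname{Spec}R$ is finite over a power series ring over $k$ in $d'\ge1$ variables. Then $\kappa$ has transcendence degree $n-1-d'$ over $F_{d'}$, and by induction
\begin{equation}\label{eqHor}
u(\kappa)\le\max\{2u_{n-2}(k),\,6\cdot2^{n-1}\}.
\end{equation}
By \eqref{eqRes}, $2u_{n-2}(k)\le u_{n-1}(k)$. So Theorem~\ref{thmDiv} gives the upper bound.

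For the lower bound, let $E/k$ be finitely generated of transcendence degree $n-1$, and let $x_2,\dotsc,x_d\in E$ be algebraically independent over $k$. Embed $F_d$ in $E(\!(t)\!)$ by $t_1=t$ and $t_l=tx_l$. The compositum $EF_d$ is finitely generated of transcendence degree at most $m$ over $F_d$. It has a discrete valuation with residue field $E$. Now use \eqref{eqRes}.

Finally, the $u$-invariant never equals $5$ \cite[\S XI.6]{Lam}. So $u_0(k)>4$ implies $2u_{n-1}(k)\ge2^nu_0(k)\ge6\cdot2^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Each $E$ in the statement is the function field of a hypersurface in $\mathbb P_k^{n-1}$. View $\mathbb P^{n-1}_k$ as the exceptional divisor of the blowup of $\operatorname{Spec}k[\![t_1,\dotsc,t_n]\!]$ at its closed point. The generic point of the hypersurface then has codimension $2$. Its order valuation is a discrete valuation of $F_n$ with residue field $E(x)$. Thus $U\le u(F_n)$. The inequality $u(F_n)\le u(F_{n-1}(x))$ is \cite[Cor.~4.4]{Hu}.

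For the upper bound, take $K=F_{n-1}(x)$ and $d=n-1$. This field has the regular model $\mathbb P^1_R$. A prime divisor in the closed fibre of a regular model is either birational to $\mathbb P^1_k$ or exceptional over $\mathbb P^1_R$. By Abhyankar's theorem \cite{Ab}, exceptional divisors over a regular excellent scheme are ruled. So its function field has the form $E(x)$, and has $u$-invariant at most $U/2$. The other prime divisors satisfy \eqref{eqHor}, and $2u_{n-2}(k)\le U/2$ by \eqref{eqRes}. Theorem~\ref{thmDiv} now gives $u(K)\le\max\{U,6\cdot2^n\}$.

If $u_0(k)>4$, then $U\ge2^nu_0(k)\ge6\cdot2^n$.
\end{proof}

When $u_0(k)>4$, Hu's second equality in \eqref{eqHu} is therefore equivalent to the following statement: in transcendence degree $n-1$, ruled function fields and rational function fields over finite extensions of $k$ give the same supremum of $u$-invariants. This is true if $u_{n-1}(k)=2^{n-1}u_0(k)$. We do not know it in general.

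Our argument does not determine $u(F_n)$ when $U<6\cdot2^n$. It also does not treat positive characteristic or the Pythagoras number. We expect that the restrictions on $k$ are unnecessary.

\begin{conj}
The equalities $u(F_n)=u(F_{n-1}(x))=U$ of Theorem~\ref{thmA} hold for every $n\ge2$ and every field $k$ of characteristic different from $2$.
\end{conj}

\end{document}
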